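\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm}
\usepackage[margin=1in]{geometry}

\newcommand{\Exp}{\operatorname*{\mathbb{E}}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mubar}{\bar{\mu}}
\newcommand{\thetahat}{\hat{\theta}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\floatname{algorithm}{Simulator}

\title{Optimal Gaussian Guarantees from Two Moments,\\ for Every Adaptive Algorithm}
\author{Claude}
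\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For estimating a real mean at high confidence, finite variance is known to be as good as Gaussian noise, down to the leading constant. We give a reduction that extends this phenomenon to arbitrary tasks, including those where the data are collected adaptively. A \emph{simulator} sits between an algorithm and its environment and replaces each response by a synthetic one. Suppose the responses have second moment at most a given $\sigma^2$ in every direction, and their mean function lies in a finite class $\cF$. Then every event, in the run of every algorithm, is at most $|\cF|^{50/\eps}$ times as likely as it would be under Gaussian noise of variance $(1+\eps)\sigma^2$. The factor does not depend on the number of rounds, the dimension, or the rarity of the event, so all error exponents are preserved. The variance is optimal up to $1+\eps$, and a power of $|\cF|$ is necessary.

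For linear models the simulator has a closed form, with the cost of recursive least squares. It yields linear regression with the optimal Gaussian constant under a variance bound alone. It also lets any Gaussian algorithm for a fixed number of bandit arms run on heavy-tailed arms, with $1+o(1)$ times as many samples and failure probability $\delta^{1-o(1)}$. Finally, for general convex compact classes of noise, we use duality to determine the exact exponential price of simulation, and show that our construction attains it.
\end{abstract}

\section{Introduction}

Much of statistics is worked out for Gaussian noise and then applied to data that are not Gaussian. For estimating a real mean, nothing need be lost in this step. Catoni~\cite{Catoni}, given the variance, and Lee and Valiant~\cite{LV}, without it, achieve error $(1+o(1))\sigma\sqrt{2\log(1/\delta)/n}$ with probability $1-\delta$ on every distribution of variance $\sigma^2$.

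Is this a special property of mean estimation, or a general property of noise with two moments? Sub-Gaussian guarantees for regression, risk minimization and bandits have been obtained one problem at a time, and usually up to constant factors (Section~\ref{sec:works}). We show that the property is general. A single procedure, which is not told the task, transfers the high-confidence guarantees of any Gaussian algorithm together with their constants.

\subsection{The Model and Main Results}
\label{sec:model}

An \emph{algorithm} proceeds in rounds. In round $t$ it chooses a query $x_t\in\cX$, as a measurable function of a random seed and of what it has seen, and receives a vector $Z_t\in\Real^d$. Fixed designs, random designs and random contexts are special cases. The \emph{transcript} consists of the seed and the sequence $x_1,Z_1,x_2,Z_2,\ldots$. Any failure of the algorithm, such as a wrong answer, a large regret or a late stopping time, is an event in the transcript.

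A \emph{model} is a function $f:\cX\to\Real^d$. Fix $\sigma>0$ and $\eps\in(0,1]$. We write $Q_f$ for the law of the transcript when $Z_t$ equals $f(x_t)$ plus independent $N(0,(1+\eps)\sigma^2I)$ noise.

The real environment answers $x_t$ with a vector $Y_t$. Its law may depend on the entire past, including $x_t$, subject only to
\begin{equation}\label{eq:model}
\Exp(Y_t\mid\text{past})=f(x_t),\qquad \Exp(Y_tY_t^\top\mid\text{past})\preceq\sigma^2I .
\end{equation}
This forces $\|f(x_t)\|\le\sigma$. A \emph{simulator} reads $x_t$ and $Y_t$ and hands the algorithm a vector $Z_t$. It may use memory and randomness, but it does not know $f$. We write $P$ for the resulting law of the transcript.

\begin{theorem}\label{thm:main}
Let $\cF$ be a finite or countable class of models bounded in norm by $\sigma$, and let $\pi$ be a probability distribution with positive mass on each of them. With Simulator~\ref{alg:main}, for every algorithm, every $f\in\cF$, every environment satisfying~\eqref{eq:model}, and every event $E$,
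\[
P(E)\le\pi(f)^{-50/\eps}\,Q_f(E).
\]
\end{theorem}

For a finite class and uniform $\pi$, a Gaussian failure probability $\delta$ becomes at most $|\cF|^{50/\eps}\delta$. When $\log|\cF|=o(\log\frac1\delta)$ we can let $\eps$ tend to 0 slowly, obtaining failure probability $\delta^{1-o(1)}$ at variance $(1+o(1))\sigma^2$. The horizon is unlimited, and the same simulator serves all values of $\delta$. Appendix~\ref{app:infinite} extends the theorem to uncountable classes and misspecified models.

The next proposition shows that the variance cannot be lowered and that the factor cannot be removed.

\begin{proposition}\label{prop:lower}
Suppose that some simulator achieves the guarantee of Theorem~\ref{thm:main} with a Gaussian variance $v$ in place of $(1+\eps)\sigma^2$, and a finite factor $C$ in place of $\pi(f)^{-50/\eps}$.
\begin{enumerate}
\item[(a)] If $\cF$ consists of the two constants $\pm D$, with $0<D<\sigma$, then $v\ge D^2/\log\frac{\sigma^2}{\sigma^2-D^2}$. This bound tends to $\sigma^2$ as $D\to0$.
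\item[(b)] There are arbitrarily large finite classes for which $C\ge|\cF|^c$, where $c>0$ depends only on $v/\sigma^2$.
\end{enumerate}
\end{proposition}

Simulator~\ref{alg:main} maintains a weight for every model. For linear models this can be done in closed form.

\begin{theorem}\label{thm:linear}
Let the queries be matrices $B\in\Real^{d\times k}$, and the models be $f_\theta(B)=B\theta$ for $\theta\in\Real^k$. With Simulator~\ref{alg:linear} and parameter $\lambda>0$, for every algorithm, every $\theta$, every environment satisfying~\eqref{eq:model} for $f_\theta$, and every event $E$ determined by the first $n$ rounds,
\[
P(E)\le e^{\lambda\|\theta\|^2/2}\int_E\det\Big(I+\frac1{\lambda\sigma^2}\sum_{t=1}^nB_t^\top B_t\Big)^{25/\eps}\,\dd Q_{f_\theta}.
\]
For scalar responses, each round takes $O(k^2)$ arithmetic operations and one Gaussian draw.
\end{theorem}

For example, consider linear bandits with actions, parameter and noise variance bounded by 1. Every high-probability guarantee proved for Gaussian noise of variance 4 now holds for heavy-tailed noise, with $O(k\log n)$ added to $\log\frac1\delta$. A term of this order is already present in the standard sub-Gaussian confidence sets~\cite{APS}.

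Condition~\eqref{eq:model} bounds the second moment, and not just the variance. Some such condition is needed. The environments behind Proposition~\ref{prop:lower}(a) have variance $\sigma_0^2=\sigma^2-D^2$, and the lower bound $D^2/\log(1+D^2/\sigma_0^2)$ is unbounded in $D$. In applications, subtracting a rough pilot estimate makes the second moment almost equal to the variance. The following two corollaries accordingly assume only a variance bound, and allow arbitrary means.

\begin{corollary}[Any task on $K$ arms]\label{cor:arms}
For all $K,d$ and $\eps\in(0,1]$ there is a constant $C$ such that the following holds whenever $2\le L\le n/C$. Take any algorithm that adaptively draws at most $n$ samples from $K$ arms $N(\mu_i,\sigma^2I_d)$, and let $Q$ be the law of its transcript. The algorithm can be run on any $K$ distributions with means $\mu_i$ and covariances at most $\sigma^2I_d$, using at most $(1+\eps)n$ samples, so that every event satisfies
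\[
P(E)\le L^C\,Q(E)+e^{-L}.
\]
\end{corollary}

Take $L=\log\frac1\delta$ and let $(L/n,\delta)\to(0,0)$, which is the regime of~\cite{LV}. Then whatever can be done with $n$ Gaussian samples and failure probability $\delta$ can be done with $(1+o(1))n$ heavy-tailed samples and failure probability $\delta^{1-o(1)}$. This covers best-arm identification, ranking, thresholding and estimation under any loss. We do not need to know what the best Gaussian algorithm is. The case $K=d=1$, applied to the sample mean, recovers Catoni's constant.

\begin{corollary}[Linear regression]\label{cor:regression}
There are universal constants $c,C>0$ with the following property. Let $x_1,\ldots,x_n\in\Real^k$ have $G=\sum_ix_ix_i^\top\succ0$ and maximum leverage $\ell=\max_ix_i^\top G^{-1}x_i$. Let $\eps,\delta\in(0,\frac12]$ and $L=\log\frac2\delta$, and suppose $\ell k^2L\le c\eps^2$. There is a polynomial-time estimator, given $\sigma$, such that for all $\theta\in\Real^k$ and all independent responses with means $\ip{x_i}\theta$ and variances at most $\sigma^2$, with probability at least $1-\delta$,
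\[
\|G^{1/2}(\thetahat-\theta)\|\le(1+3\eps)\,\sigma\left(\sqrt{2L}+C\sqrt{\frac k\eps\log\frac L\eps}\right).
\]
\end{corollary}

When $\ell k^2L\to0$ and $k\log L=o(L)$, the error is $(1+o(1))\sigma\sqrt{2\log\frac1\delta}$. No estimator does better, even under Gaussian noise.

Our last result shows that the construction is not tied to two moments or to Gaussian targets. For laws $(P_f)_{f\in\cF}$ and a distribution $p$ on a finite set $\cF$, the \emph{Hellinger transform} is $H_p((P_f))=\int\prod_f(\dd P_f)^{p(f)}$, where factors of weight zero are omitted.

\begin{theorem}\label{thm:duality}
Let $\cF$ and $\cX$ be finite. For each pair $f,x$, let $\cP_{f,x}$ be a nonempty, convex, weakly compact set of laws on $\Real^d$, and let $Q_{f,x}$ be a law with an everywhere positive density. Replace~\eqref{eq:model} by the requirement that the conditional law of $Y_t$ lies in $\cP_{f,x_t}$, and define $Q_f$ by drawing $Z_t$ from $Q_{f,x_t}$. Let $C_n$ be the infimum of the factors $C$ for which some simulator guarantees $P(E)\le CQ_f(E)$ for all algorithms, models, environments and $n$-round events. Then
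\[
\lim_{n\to\infty}\frac{\log C_n}n=\Lambda,\qquad\text{where}\quad\Lambda=\sup_{x,\;p,\;P_f\in\cP_{f,x}}\log\frac{H_p((P_f))}{H_p((Q_{f,x}))}.
\]
\end{theorem}

In particular, simulation with a subexponential factor is possible exactly when the Hellinger transforms of a single round are ordered. Adaptivity, whether of the algorithm or of the noise, creates no further obstacle.

Our results have two limitations. First, the simulators take $\sigma$ as input, so they do not subsume the unknown-variance theorem of~\cite{LV}. This is inherent in simulation: a very rare value can change the second moment without appearing in the sample, whereas Gaussian transcripts of different variances are easy to tell apart. Second, constants transfer sharply only when $\log\frac1\delta$ dominates the complexity of the class. Proposition~\ref{prop:lower}(b) shows that a complexity factor is unavoidable, but we do not know whether its exponent must grow like $1/\eps$.

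\subsection{Our Approach}

The simulator generates synthetic data, and uses the real data only to steer them. For each model $g$ it tracks two quantities. One is the Gaussian likelihood that $g$ assigns to the synthetic data. The other is the wealth of a gambler who bets against $g$ on the real data, at odds that are fair or worse for every noise distribution allowed by~\eqref{eq:model}. The simulator may make a model look implausible to the algorithm only to the extent that the gambler has won against that model. The gambler cannot expect to win against the true model, and this gives the theorem.

\subsection{Motivation: Splitting $\frac12$ into $\frac13+\frac16$}

Our bets are built from the polynomial $1-a+a^2/3$. The following heuristic, which the proofs do not use, explains the coefficient.

\begin{example}
Let $\sigma=1$, ignore $\eps$, and suppose all means are small. Take a distribution over models $g$. Let $\mubar$ be the average of $g(x)$ at the current query, and let $\Delta=g(x)-\mubar$. Returning a draw from $N(\mubar,I)$ costs model $g$ about $\|\Delta\|^2/2$ in log-likelihood. The bets must repay this cost on average over $g$, whatever the real response $y$ is.

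Put $a=\ip\Delta y$. Try the bet $1-a+ca^2$, divided by its largest possible expectation under model $g$. On average over $g$, the division contributes $(1-c)\Exp\|\Delta\|^2$ to the logarithm. With Catoni's choice $c=\frac12$ this repays the cost exactly, so the numerator must have nonnegative average logarithm. But
\[
\log(1-a+ca^2)=-a+\left(c-\tfrac12\right)a^2+\left(c-\tfrac13\right)a^3+O(a^4),
\]
and when the distribution of $\Delta$ is skewed, the cubic term has the wrong sign for either $y$ or $-y$.

The choice $c=\frac13$ removes the cubic term and leaves an average deficit of $s=\frac16\Exp a^2$. The simulator can compute $s$, and adds it to the numerator of every bet. This costs only $\frac16\Exp\|\Delta\|^2$ in the denominator, which is exactly what lowering $c$ has saved.
\end{example}

Adding $s$ acts like discarding a fraction $s/(1+s)$ of the response. When estimating a real mean, the relevant models have $\Delta^2\approx\frac2n\log\frac1\delta$, so the total discarded weight is about $\frac13\log\frac1\delta$. This is the quantity that Lee and Valiant~\cite{LV} obtained from their third-order correction.

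\subsection{Key Contributions in Our Construction and Analysis}

The first contribution is a way to turn tests into a simulator. We draw each synthetic response from a power mean of the Gaussian densities, weighted by the bets, with a small \emph{negative} exponent. The density of the whole transcript then telescopes. A statement about all algorithms and all events reduces to checking that one integral, for one round, is at least 1.

The second is a family of bets for which this holds at the optimal variance, for every distribution over models and in every dimension. In an adaptive problem we have no control over this distribution, so a bound for pairs of models would not suffice.

\section{Related Work}
\label{sec:works}

On the real line, the sharp constant is due to Catoni~\cite{Catoni} and Lee and Valiant~\cite{LV}; van Parys and Zwart~\cite{PZ} study optimal estimators by convex analysis. In $\Real^d$, Lugosi and Mendelson~\cite{LM} obtained the sub-Gaussian rate up to constants, and Gupta, Hopkins and Price~\cite{GHP} improved the constant. Recently, Lee, Mathashery, Valiant and Wang~\cite{LMVW} and Rubtsov~\cite{Rubtsov} attained the sharp constant with unknown scale, the latter whenever $d=o(\log\frac1\delta)$ and $\log\frac1\delta=o(n)$. Their analyses use a quadratic polynomial plus a fitted quadratic form, as our bets do. All of these works estimate a single mean from i.i.d.\ samples.

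For regression, risk minimization and bandits under heavy tails, see~\cite{HS,BJL,BCL,TLSJ}. These works design an estimator or an algorithm for each problem. Agrawal, Juneja and Glynn~\cite{AJG} give asymptotically optimal algorithms for fixed-confidence best-arm identification under moment constraints. We know of no earlier reduction that preserves the Gaussian error exponent of an arbitrary algorithm under two moments.

Simulating one experiment from another is the subject of the theory of Blackwell and Le Cam~\cite{Torgersen}. Efficient reductions between specific noise distributions appear in~\cite{LBP}, and diffusion limits for sequential experiments in~\cite{KW}. The approximations there are in total variation or in distribution, so they do not control events rarer than the approximation error. Exact simulation in large samples is related to R\'enyi divergences in~\cite{MPST,FFHT}, and these are the closest antecedents of Theorem~\ref{thm:duality}. They concern i.i.d.\ samples from fully specified laws.

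Several of our tools are standard. Betting with Catoni's polynomial appears in~\cite{WR}. The telescoping argument is modelled on Vovk's aggregating algorithm~\cite{Vovk}. The projection and the determinant in Theorem~\ref{thm:linear} are familiar from the online Newton method~\cite{HAK} and from self-normalized bounds~\cite{APS}. The duality step in Theorem~\ref{thm:duality} extends the usual construction of tests between two convex hypotheses~\cite{GJN}.

\section{Our Simulator}
\label{sec:simulator}

Throughout Sections~\ref{sec:simulator} to~\ref{sec:lemmas} we rescale responses and models so that the Gaussian variance $(1+\eps)\sigma^2$ is 1. Set
\[
h(a)=1-a+\frac{a^2}3,\qquad\gamma=\frac\eps{50},\qquad\kappa=\frac16+4\gamma,\qquad b=\frac{\sigma^2}3+\frac\gamma2,\qquad\beta=\frac12-\frac{\sigma^2}3-\gamma .
\]
Since $\frac12\le\sigma^2\le1-\frac\eps2=1-25\gamma$, we have
\begin{equation}\label{eq:constants}
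0<\beta\le\tfrac13,\qquad\beta-\sigma^2\kappa=\tfrac12(1-\sigma^2)-\gamma-4\sigma^2\gamma\ge6\gamma .
\end{equation}

\begin{algorithm}[ht]
\caption{The Main Simulator}
\label{alg:main}
\vspace*{2mm}
Start with $p_1=\pi$. In round $t$, given the query $x$ and the real response $Y$:
\begin{enumerate}
\item Let $\mubar=\Exp_{g\sim p_t}g(x)$, $\ \Delta_g=g(x)-\mubar$, and $S=\kappa\Exp_{g\sim p_t}\Delta_g\Delta_g^\top$.
\item Let $q_g$ be the density of $N(g(x),I)$, and define the bets
\begin{equation}\label{eq:bet}
e_g(y)=\big(h(\ip{\Delta_g}y)+y^\top Sy\big)\exp\big(\ip{\Delta_g}{g(x)}-b\|\Delta_g\|^2-\sigma^2\tr S\big).
\end{equation}
\item Return a vector $Z$ drawn from the density proportional to $M(Y,\cdot)$, where
\[
M(y,z)=\Big(\Exp_{g\sim p_t}\big[(e_g(y)\,q_g(z))^{-\gamma}\big]\Big)^{-1/\gamma}.
\]
\item Set $p_{t+1}(g)=p_t(g)\left(\dfrac{M(Y,Z)}{e_g(Y)\,q_g(Z)}\right)^{\gamma}$.
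\end{enumerate}
\end{algorithm}

\subsection{Meaning of the Simulator}

The number $e_g(Y)$ is the factor by which the gambler's wealth against $g$ grows. A model gains weight in Step 4 when $e_g(Y)q_g(Z)$ is small, that is, when the real data give little evidence against it but the synthetic data make it look unlikely. The weights therefore point to the models that the simulator has treated unfairly. The function $M$ is a soft minimum over these models, so Step 3 favours outputs that are plausible under all of them.

\subsection{Structural Properties of the Simulator}

The definition of $M$ ensures that $p_{t+1}$ is a probability distribution. Steps 3 and 4 make no use of the form of the bets or of the target densities, and we will use them in three settings.

\begin{definition}\label{def:scheme}
A \emph{reweighting scheme} is a simulator that follows Steps 3 and 4, for some $\gamma>0$, some positive functions $e_g$ chosen before $Y_t$ is seen, and positive target densities $q_g$ determined by $x_t$. Its \emph{mass} in a round is $J(y)=\int M(y,z)\,\dd z$. We require $M>0$ and $J<\infty$. The weights $p_t$ may be probability mass functions or densities.
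\end{definition}

Simulator~\ref{alg:main} meets these requirements because $h\ge\frac14$, the models are bounded, and $M\le\Exp_g[e_gq_g]$ by the power mean inequality.

The bound $\sigma^2I$ in~\eqref{eq:model} is only a normalization. Suppose the second moment about a known centre $c(x)$ is at most a known matrix $\Sigma(x)\succ0$. Applying the simulator to $\Sigma(x)^{-1/2}(Y-c(x))$, and then undoing this map, simulates Gaussian noise of covariance $(1+\eps)\Sigma(x)$.

\subsection{A Closed Form for Linear Models}

For linear models we replace~\eqref{eq:bet} by a smaller bet whose logarithm is quadratic in $\theta$. The weights then stay Gaussian, with mean $\thetahat$ and covariance $(\gamma A)^{-1}$. We write $\|u\|_A^2=u^\top Au$.

\begin{algorithm}[ht]
\caption{The Simulator for Linear Models}
\label{alg:linear}
\vspace*{2mm}
Start with $\thetahat=0$ and $A=\lambda I$. In each round, given the query $B$ and the real response $Y$:
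\begin{enumerate}
\item Project $\thetahat$ onto $\{u:\|Bu\|\le1\}$ in the norm $\|\cdot\|_A$. Let $\mubar=B\thetahat$.
\item Let $S=\frac\kappa\gamma B(A+2\beta B^\top B)^{-1}B^\top$ and $w=1/(1+Y^\top SY)$.
\item Let $A^+=A+B^\top\big((2\beta+\gamma)I-\frac w3YY^\top\big)B$ and $T=B(A^+)^{-1}B^\top$.
\item Return $Z\sim N\big((I+T)^{-1}(\mubar+wTY),\ (I+T)^{-1}\big)$.
\item Replace $\thetahat$ by $\thetahat+(A^+)^{-1}B^\top(wY-Z)$, and $A$ by $A^+$.
\end{enumerate}
\end{algorithm}

Step 5 shows the steering explicitly: the simulator corrects for the difference between the down-weighted real response and its own output. For $d=1$, Step 1 is a projection onto a slab and all matrix updates have rank one. Maintaining $A^{-1}$ then gives the running time stated in Theorem~\ref{thm:linear}.

\section{Analyzing Our Simulator}
\label{sec:analysis}

Theorems~\ref{thm:main} and~\ref{thm:linear} follow from one proposition about reweighting schemes and three lemmas about a single round.

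\begin{proposition}\label{prop:main}
Run a reweighting scheme for $n$ rounds. Fix a model $f$, and let $m_t$ be the conditional expectation, given the past, of the bet $e_f(Y_t)$ of round $t$. Suppose that almost surely every round has mass $J(Y_t)\ge e^{-\eta}$, and
\[
\prod_{t=1}^nm_t\le m,\qquad\frac{p_{n+1}(f)}{p_1(f)}\le R,
\]
where $\eta,m$ are constants and $R$ is a function of the transcript. Then every $n$-round event satisfies
\[
P(E)\le m\,e^{n\eta}\int_ER^{1/\gamma}\,\dd Q_f .
\]
The same holds if, at the start of each round, the weights are replaced by another distribution whose value at $f$ is no smaller.
\end{proposition}

\begin{lemma}\label{lem:fair}
Define $e_f$ by~\eqref{eq:bet}, with any vector $\Delta_f$ and any matrix $S\succeq0$. If $Y$ has mean $\mu$ and $\Exp YY^\top\preceq\sigma^2I$, then $\Exp e_f(Y)\le\exp\big(\|\mu-f(x)\|^2/(2\gamma)\big)$.
\end{lemma}

\begin{lemma}\label{lem:mass}
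In every round of Simulator~\ref{alg:main}, $J(y)\ge1$ for all $y\in\Real^d$.
\end{lemma}

\begin{lemma}\label{lem:linear}
In Simulator~\ref{alg:linear} the matrix $A$ stays positive definite. Steps 2 to 5 form a round of a reweighting scheme with weights $N(\thetahat,(\gamma A)^{-1})$ and targets $N(B\theta,I)$. Its bets are at most those in~\eqref{eq:bet}, with $\Delta_\theta=B\theta-\mubar$ and the matrix $S$ of Step 2, and $J(y)\ge1$ for all $y$.
\end{lemma}

We prove the proposition and the two theorems here, and the lemmas in Section~\ref{sec:lemmas}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Write $e_t,q_t,M_t,J_t$ for $e_f(Y_t),q_f(Z_t),M(Y_t,Z_t),J(Y_t)$ in round $t$. By Step 4,
\[
\frac{M_t}{e_tq_t}=\left(\frac{p_{t+1}(f)}{p_t(f)}\right)^{1/\gamma}.
\]
If the weight of $f$ is raised at the start of the round, this holds with ``$\le$'' for the original $p_t(f)$. In either case the product telescopes, giving $\prod_tM_t/(e_tq_t)\le R^{1/\gamma}$.

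Let $\mathbf P$ be the joint law of the transcript and the real responses. Define a second law $\mathbf Q$ on the same space, with the same seed and the same rule for choosing queries. In round $t$, draw $Y_t$ from its conditional law under $\mathbf P$ reweighted by $e_f(\cdot)/m_t$. Then draw $Z_t$ from $q_f$, regardless of $Y_t$. The algorithm never sees the real responses, so under $\mathbf Q$ the transcript has law $Q_f$.

All the factors involved are positive, so $\mathbf P$ and $\mathbf Q$ have the same null sets, and
\[
\frac{\dd\mathbf P}{\dd\mathbf Q}=\prod_{t=1}^n\frac{m_t}{e_t}\cdot\frac{M_t/J_t}{q_t}\le m\,e^{n\eta}R^{1/\gamma}.
\]
Integrating over $E$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:fair} gives $m_t\le1$, Lemma~\ref{lem:mass} gives $J\ge1$, and $p_{n+1}(f)\le1$. Proposition~\ref{prop:main} therefore applies with $m=1$, $\eta=0$ and $R=1/\pi(f)$. This proves the inequality for events determined by finitely many rounds. These events form an algebra, and the inequality is preserved under monotone limits. By the monotone class theorem it holds for all events.
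\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Lemmas~\ref{lem:fair} and~\ref{lem:linear} give $m_t\le1$ and $J\ge1$. The true parameter satisfies $\|B_t\theta\|\le\sigma\le1$. Hence the projection in Step 1 does not increase $\|\theta-\thetahat\|_A$, and does not decrease the density of the weights at $\theta$.

Since $2\beta+\gamma\le1$, the final matrix satisfies $0\prec A\preceq\lambda I+\sum_tB_t^\top B_t$. Bounding the final Gaussian density by its maximum gives
\[
\frac{p_{n+1}(\theta)}{p_1(\theta)}\le e^{\gamma\lambda\|\theta\|^2/2}\det\Big(I+\frac1\lambda\sum_tB_t^\top B_t\Big)^{1/2}.
\]
Apply Proposition~\ref{prop:main} with $R$ equal to the right hand side. Undoing the rescaling divides $B_t^\top B_t$ by $(1+\eps)\sigma^2\ge\sigma^2$, which gives the stated bound.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:fair},~\ref{lem:mass} and~\ref{lem:linear}}
\label{sec:lemmas}

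\begin{proof}[Proof of Lemma~\ref{lem:fair}]
Write $\Delta=\Delta_f$. The first factor of~\eqref{eq:bet} has expectation at most
\[
1-\ip\Delta\mu+\tfrac{\sigma^2}3\|\Delta\|^2+\sigma^2\tr S\le\exp\big(-\ip\Delta\mu+\tfrac{\sigma^2}3\|\Delta\|^2+\sigma^2\tr S\big).
\]
Thus $\log\Exp e_f(Y)\le\ip\Delta{f(x)-\mu}-\frac\gamma2\|\Delta\|^2\le\|f(x)-\mu\|^2/(2\gamma)$.
\end{proof}

The other two lemmas rest on the following properties of $h$.

\begin{lemma}\label{lem:scalar}
For all $a\in\Real$ and $0<r\le\frac14$,
\[
\text{(a)}\quad\log h(a)\ge-a-\frac{a^2}6,\qquad\qquad\text{(b)}\quad h(a)^{-r}\le1+ra+r\Big(\frac16+2r\Big)a^2 .
\]
\end{lemma}

\begin{proof}
The function $\log h(a)+a+a^2/6$ vanishes at 0 and has derivative $a^3/(9h(a))$. This proves (a).

For (b), let $X=-\log h(a)$, so $X\le\log4$. If $X>0$, then $0<a<3$, and (a) gives $X\le\frac32a$. If $X\le0$, then $h(a)\le e^{|a|}$ gives $|X|\le|a|$. In both cases $X^2\le\frac94a^2$. By Taylor's theorem and (a),
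\[
e^{rX}\le1+rX+\tfrac12\,4^r\,r^2X^2\le1+r\big(a+\tfrac16a^2\big)+2r^2a^2.\qedhere
\]
\end{proof}

We next remove the integral over $z$. Let $\varphi$ be the standard Gaussian density and put $\zeta=z-\mubar$. Then $q_g(z)=\varphi(\zeta)\exp(\ip\zeta{\Delta_g}-\|\Delta_g\|^2/2)$. Jensen's inequality for the convex function $u\mapsto u^{-1/\gamma}$ shows that, for any positive bets,
\begin{align}
J(y)&=\Exp_{\zeta\sim\varphi}\Big[\Big(\Exp_g\big[e_g(y)^{-\gamma}\,e^{-\gamma\ip\zeta{\Delta_g}+\gamma\|\Delta_g\|^2/2}\big]\Big)^{-1/\gamma}\Big]\nonumber\\
&\ge\Big(\Exp_g\big[e_g(y)^{-\gamma}\,e^{\gamma(1+\gamma)\|\Delta_g\|^2/2}\big]\Big)^{-1/\gamma}.\nonumber
\end{align}
Consider bets of the form~\eqref{eq:bet}, with the first factor replaced by any positive quantity $F_g$. We have $g(x)=\mubar+\Delta_g$ and $1-b-\frac{1+\gamma}2=\beta$. So to prove $J(y)\ge1$ it suffices to show
\begin{equation}\label{eq:goal}
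\Exp_g\big[F_g^{-\gamma}\,e^{\gamma U_g}\big]\le e^{-\gamma\sigma^2\tr S},\qquad\text{where}\quad U_g=-\ip{\Delta_g}\mubar-\beta\|\Delta_g\|^2 .
\end{equation}
Below we abbreviate $a=\ip{\Delta_g}y$, $s=y^\top Sy$ and $w=1/(1+s)$. Note that
\begin{equation}\label{eq:w}
h(a)+s=(1+s)\big(w\,h(a)+1-w\big),\qquad ws\le\min\big(1,\log(1+s)\big).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:mass}}

Here $F_g=h(a)+s$. We bound the two factors in~\eqref{eq:goal} separately.

Under $g\sim p_t$ we have $\Exp a=0$ and $\kappa\Exp a^2=s$. Lemma~\ref{lem:scalar}(b) with $r=2\gamma$ therefore gives $\Exp[h(a)^{-2\gamma}]\le1+2\gamma s$. By~\eqref{eq:w} and convexity of $u\mapsto u^{-2\gamma}$,
\[
\Exp[F_g^{-2\gamma}]\le(1+s)^{-2\gamma}\big(w\Exp[h(a)^{-2\gamma}]+1-w\big)\le(1+s)^{-2\gamma}(1+2\gamma ws)\le1 .
\]

For the second factor, let $V=\Exp\|\Delta_g\|^2$, so that $\tr S=\kappa V$ and $\Exp U_g=-\beta V$. Since $\|\mubar\|\le1$, $\|\Delta_g\|\le2$ and $\beta\le\frac13$, we have $|U_g|\le\frac53\|\Delta_g\|$. Hence $\Exp U_g^2\le3V$ and $2\gamma|U_g|\le1$. Using $e^u\le1+u+u^2$ for $|u|\le1$, and then~\eqref{eq:constants},
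\[
\Exp e^{2\gamma U_g}\le1-2\gamma(\beta-6\gamma)V\le e^{-2\gamma\sigma^2\tr S}.
\]
The Cauchy--Schwarz inequality now gives~\eqref{eq:goal}.\qed

\subsection{Proof of Lemma~\ref{lem:linear}}

Assume $A\succ0$ at the start of the round. Let $u=\theta-\thetahat$, so that $u\sim N(0,(\gamma A)^{-1})$ under the weights and $\Delta_\theta=Bu$. We use the bets with first factor
\[
F_\theta=(1+s)\exp\big(-w(a+a^2/6)\big).
\]
By Lemma~\ref{lem:scalar}(a), the weighted AM--GM inequality and~\eqref{eq:w}, we have $F_\theta\le(1+s)h(a)^w\le h(a)+s$. So these bets are at most those in~\eqref{eq:bet}.

\paragraph{Positive definiteness.} Let $A'=A+2\beta B^\top B$ and $A''=A'-\frac w3B^\top yy^\top B$. By Step 2, $B(A')^{-1}B^\top=\frac\gamma\kappa S$. Hence
\[
\rho:=\frac w3\,y^\top B(A')^{-1}B^\top y=\frac{\gamma ws}{3\kappa}\le2\gamma<1 .
\]
It follows that $A''\succeq(1-\rho)A'\succ0$ and $\det A''=(1-\rho)\det A'$. In particular $A^+=A''+\gamma B^\top B\succ0$.

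\paragraph{The closed form.} Up to terms that depend on neither $\theta$ nor $z$,
\[
-\log\big(e_\theta(y)q_\theta(z)\big)=\tfrac12\|z-\mubar\|^2+\ip{Bu}{wy-z}+\tfrac w6\ip{Bu}y^2-\big(\beta+\tfrac\gamma2\big)\|Bu\|^2 .
\]
Therefore the density of the weights, multiplied by $(e_\theta(y)q_\theta(z))^{-\gamma}$, is proportional to
\[
\exp\Big(\gamma\big[\tfrac12\|z-\mubar\|^2+\ip u{B^\top(wy-z)}-\tfrac12u^\top A^+u\big]\Big).
\]
As a function of $u$, this is Gaussian with mean $(A^+)^{-1}B^\top(wy-z)$ and covariance $(\gamma A^+)^{-1}$, as in Step 5. Integrating over $u$ and raising to the power $-1/\gamma$ shows that $M(y,z)$ is proportional to $\exp(-\frac12\|z-\mubar\|^2-\frac12\|z-wy\|_T^2)$. This is the Gaussian law in Step 4.

\paragraph{The mass.} The left hand side of~\eqref{eq:goal} is a Gaussian integral, equal to
\[
(1+s)^{-\gamma}\left(\frac{\det A}{\det A''}\right)^{1/2}\exp\Big(\frac\gamma2\big\|B^\top(wy-\mubar)\big\|^2_{(A'')^{-1}}\Big).
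\]
We bound its parts as follows:
\begin{align*}
\tfrac12\log\frac{\det A}{\det A'}&=\tfrac12\log\det\big(I-2\beta(A')^{-1}B^\top B\big)\le-\frac{\beta\gamma}\kappa\tr S,\\
\tfrac12\log\frac{\det A'}{\det A''}&\le\frac\rho{2(1-\rho)}\le\frac{\gamma\,ws}{6\kappa(1-2\gamma)},\\
\frac\gamma2\big\|B^\top(wy-\mubar)\big\|^2_{(A'')^{-1}}&\le\frac{\gamma^2\|wy-\mubar\|_S^2}{2\kappa(1-2\gamma)}\le\frac{\gamma^2(ws+\tr S)}{\kappa(1-2\gamma)} .
\end{align*}
The last step uses $w\le1$ and $\|\mubar\|\le1$, the latter by Step 1. Since $\gamma\le\frac1{50}$, we have $\frac16+\gamma\le\kappa(1-2\gamma)$ and $\frac\gamma{1-2\gamma}\le2\gamma$. The three bounds thus sum to at most
\[
\gamma ws-\frac{\gamma(\beta-2\gamma)}\kappa\tr S\le\gamma\log(1+s)-\gamma\sigma^2\tr S,
\]
by~\eqref{eq:constants} and~\eqref{eq:w}. This proves~\eqref{eq:goal}.\qed

\section{Duality Analysis and Lower Bounds}

We now show that the Hellinger transform governs whether good bets exist. The lower bounds use two of its standard properties.

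\begin{fact}[\cite{Torgersen}]\label{fact:hellinger}
We have $H_p((P_f^{\otimes n}))=H_p((P_f))^n$. Applying the same Markov kernel to every $P_f$ does not decrease $H_p((P_f))$.
\end{fact}

Suppose a simulator achieves the factor $C$ for $n$ rounds. Let the algorithm repeat one query $x$, and under model $f$ let the responses be i.i.d.\ with law $P_f$. The law $R_f$ of $(Z_1,\ldots,Z_n)$ satisfies $R_f\le CQ_{f,x}^{\otimes n}$, so Fact~\ref{fact:hellinger} gives
\begin{equation}\label{eq:converse}
H_p((P_f))^n\le H_p((R_f))\le C\,H_p((Q_{f,x}))^n .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:duality}}

Inequality~\eqref{eq:converse} gives $C_n\ge e^{n\Lambda}$. Also $\Lambda$ is finite, because $H_p((P_f))\le1$ and $H_p((Q_{f,x}))$ is positive and continuous in $p$. For the upper bound, fix $\eta>\Lambda$.

\paragraph{Finding the bets.} Fix a query $x$ and weights $p$. Let $\mathcal U$ be the set of tuples $(u_f)$ of bounded continuous functions with $\sum_fp(f)u_f=0$. For any laws $P_f$ we claim that
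\begin{equation}\label{eq:variational}
\inf_{u\in\mathcal U}\ \sum_fp(f)\int e^{u_f}\,\dd P_f\le H_p((P_f)).
\end{equation}
Let $\nu=\sum_fP_f$ and $r_f=\dd P_f/\dd\nu\in[0,1]$. For $\tau>0$, take $u_f=\sum_gp(g)\log(r_g+\tau)-\log(r_f+\tau)$. The objective is then at most $\int\prod_g(r_g+\tau)^{p(g)}\dd\nu$, which tends to $H_p((P_f))$ as $\tau\to0$. To make the $u_f$ continuous, approximate each $r_f$ $\nu$-almost everywhere by continuous functions with values in $[0,1]$, and use dominated convergence at fixed $\tau$. This proves~\eqref{eq:variational}.

The objective in~\eqref{eq:variational} is convex and continuous in $u$. It is affine and continuous in $(P_f)$, which ranges over the compact convex set $\prod_f\cP_{f,x}$. Under these conditions, Sion's minimax theorem~\cite{Sion} allows the infimum over $u$ and the supremum over $(P_f)$ to be exchanged. So there is a single $u\in\mathcal U$ with
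\[
\sum_fp(f)\,c_f<e^\eta H_p((Q_{f,x})),\qquad\text{where}\quad c_f=\sup_{P_f\in\cP_{f,x}}\int e^{u_f}\dd P_f .
\]
Set $e_f=e^{u_f}/c_f$. This bet has expectation at most 1 under every law in $\cP_{f,x}$. Let $q_f$ be the density of $Q_{f,x}$. By the AM--GM inequality, for all $y$,
\begin{equation}\label{eq:geometric}
\int\prod_f\big(e_f(y)q_f(z)\big)^{p(f)}\dd z=\frac{H_p((Q_{f,x}))}{\prod_fc_f^{p(f)}}>e^{-\eta}.
\end{equation}

\paragraph{Passing to a positive $\gamma$.} View the mass $J$ as a function of $\gamma\in[0,1]$, of the weights, and of the vector of bet values in $(0,\infty)^{\cF}$. At $\gamma=0$ the power mean is read as the geometric mean. This function is jointly continuous by dominated convergence, since the integrand is at most $\sum_fe_fq_f$.

The vectors $(e_f(y))_f$, for $y\in\Real^d$, have compact closure in $(0,\infty)^{\cF}$. On this closure the mass at $(0,p)$ equals the constant in~\eqref{eq:geometric}. Hence the same bets give $J(y)>e^{-\eta}$ for all $y$, all weights in a neighbourhood of $p$, and all sufficiently small $\gamma$.

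Finitely many such neighbourhoods cover the simplex, and $\cX$ is finite. So there is one $\gamma>0$, and a finite list of bets, such that for every query and all weights some member of the list gives $J\ge e^{-\eta}$. Run this reweighting scheme from uniform weights. Proposition~\ref{prop:main} gives $C_n\le|\cF|^{1/\gamma}e^{n\eta}$. Since $\eta>\Lambda$ was arbitrary, the theorem follows.\qed

\subsection{Proof of Proposition~\ref{prop:lower}}

For (a), take the two laws on $\{-\sigma,\sigma\}$ with means $\pm D$, and equal weights. Their Hellinger transform is $(1-D^2/\sigma^2)^{1/2}$, while that of $N(\pm D,v)$ is $e^{-D^2/(2v)}$. Inequality~\eqref{eq:converse} holds for every $n$ with the same $C$, so $1-D^2/\sigma^2\le e^{-D^2/v}$. This is the claim.

For (b), let $\cX=\{1,\ldots,n\}$, and let $\cF$ consist of the zero function and the $2^n$ functions with values in $\{-\sigma,\sigma\}$. The algorithm queries each point once. Under the zero model, let the responses be independent and uniform on $\{-\sigma,\sigma\}$. Under every other model, let them be noiseless.

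The law $R_0$ of the synthetic responses under the zero model is then the average of their laws under the other models. Hence $R_0$ is at most $C$ times $N(0,v)^{\otimes n}$, and also at most $C$ times $(\frac12N(-\sigma,v)+\frac12N(\sigma,v))^{\otimes n}$. Integrating the geometric mean of these two bounds gives $1\le C\rho^n$, where $\rho<1$ depends only on $v/\sigma^2$. Since $|\cF|\le3^n$, the claim follows.\qed

\begin{thebibliography}{99}\small

\bibitem{APS} Y.~Abbasi-Yadkori, D.~P\'al and C.~Szepesv\'ari. Improved algorithms for linear stochastic bandits. \emph{NeurIPS}, 2011.

\bibitem{AJG} S.~Agrawal, S.~Juneja and P.~Glynn. Optimal $\delta$-correct best-arm selection for heavy-tailed distributions. \emph{ALT}, 2020.

\bibitem{BJL} C.~Brownlees, E.~Joly and G.~Lugosi. Empirical risk minimization for heavy-tailed losses. \emph{Annals of Statistics}, 2015.

\bibitem{BCL} S.~Bubeck, N.~Cesa-Bianchi and G.~Lugosi. Bandits with heavy tail. \emph{IEEE Transactions on Information Theory}, 2013.

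\bibitem{Catoni} O.~Catoni. Challenging the empirical mean and empirical variance: a deviation study. \emph{Annales de l'IHP, Probabilit\'es et Statistiques}, 2012.

\bibitem{FFHT} M.~U.~Farooq, T.~Fritz, E.~Haapasalo and M.~Tomamichel. Matrix majorization in large samples. \emph{IEEE Transactions on Information Theory}, 2024.

\bibitem{GJN} A.~Goldenshluger, A.~Juditsky and A.~Nemirovski. Hypothesis testing by convex optimization. \emph{Electronic Journal of Statistics}, 2015.

\bibitem{GHP} S.~Gupta, S.~B.~Hopkins and E.~Price. Beyond Catoni: sharper rates for heavy-tailed and robust mean estimation. \emph{COLT}, 2024.

\bibitem{HAK} E.~Hazan, A.~Agarwal and S.~Kale. Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning}, 2007.

\bibitem{HS} D.~Hsu and S.~Sabato. Loss minimization and parameter estimation with heavy tails. \emph{JMLR}, 2016.

\bibitem{KW} X.~Kuang and S.~Wager. Weak signal asymptotics for sequentially randomized experiments. \emph{Management Science}, 2024.

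\bibitem{LMVW} Lee, Mathashery, Valiant and Wang. Public draft on multivariate mean estimation, 3 November 2026. Cited as described in~\cite{Rubtsov}.

\bibitem{LV} J.~C.~H.~Lee and P.~Valiant. Optimal sub-Gaussian mean estimation in $\Real$. \emph{FOCS}, 2021. arXiv:2011.08384.

\bibitem{LBP} M.~Lou, G.~Bresler and A.~Pananjady. Computationally efficient reductions between some statistical models. arXiv preprint, 2024.

\bibitem{LM} G.~Lugosi and S.~Mendelson. Sub-Gaussian estimators of the mean of a random vector. \emph{Annals of Statistics}, 2019.

\bibitem{MPST} X.~Mu, L.~Pomatto, P.~Strack and O.~Tamuz. From Blackwell dominance in large samples to R\'enyi divergences and back again. \emph{Econometrica}, 2021.

\bibitem{PZ} B.~P.~G.~van Parys and B.~Zwart. Optimal estimators for heavy-tailed mean estimation via convex analysis. arXiv:2606.27899, 2026.

\bibitem{Rubtsov} B.~Rubtsov. Unknown-scale sharp mean estimation under finite covariance. arXiv:2612.09049, 2026.

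\bibitem{Sion} M.~Sion. On general minimax theorems. \emph{Pacific Journal of Mathematics}, 1958.

\bibitem{TLSJ} A.~Tajdini, J.~C.~H.~Lee, J.~Scarlett and K.~Jamieson. Optimal linear regression without a variance. arXiv:2611.27983, 2026.

\bibitem{Torgersen} E.~Torgersen. \emph{Comparison of Statistical Experiments}. Cambridge University Press, 1991.

\bibitem{Vovk} V.~Vovk. Aggregating strategies. \emph{COLT}, 1990.

\bibitem{WR} H.~Wang and A.~Ramdas. Catoni-style confidence sequences for heavy-tailed mean estimation. \emph{Stochastic Processes and their Applications}, 2023.

\end{thebibliography}

\appendix

\section{Theorem~\ref{thm:linear} implies Corollaries~\ref{cor:arms} and~\ref{cor:regression}}

\begin{proof}[Proof of Corollary~\ref{cor:arms}]
Constants may depend on $K,d,\eps$. Let $m=\lceil3/\eps\rceil$, and define $\eta\in(0,1)$ by $(1+\eta)^2=1+1/m$.

Draw $\lfloor\eps n/(3K)\rfloor$ samples from each arm and apply median-of-means to each coordinate. Recall that from $N\ge C_0L'$ samples this estimator has error $O(\sigma\sqrt{L'/N})$ except with probability $e^{-L'}$, for $L'\ge1$ and a universal $C_0$~\cite{HS}. Take $L'=L+\log(Kd)$. If $C$ is large enough, then except with probability $e^{-L}$ the estimates $\hat\mu_i$ satisfy
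\[
\|\theta\|^2\le C_1\sigma^2L/n\le\eta\sigma^2,\qquad\text{where}\quad\theta=(\mu_i-\hat\mu_i)_{i\le K}\in\Real^{Kd}.
\]
Condition on estimates with this property.

A fresh sample from arm $i$, minus $\hat\mu_i$, has mean $B\theta$ for a coordinate projection $B$, and second moment at most $(1+\eta)\sigma^2I$. Apply Simulator~\ref{alg:linear} with this bound, accuracy $\eta$ and $\lambda=n/(C_1\sigma^2L)$, and add $\hat\mu_i$ back to its outputs. The simulated arms are $N(\mu_i,(1+1/m)\sigma^2I)$. Over at most $2n$ rounds, the factor in Theorem~\ref{thm:linear} is at most
\[
e^{1/2}(1+2C_1L)^{25Kd/\eta}\le L^C .
\]

It remains to run the given algorithm on these slightly noisier Gaussian arms. The average of $m+1$ draws from arm $i$ has law $N(\mu_i,\sigma^2I/m)$. Generate independent $\xi_1,\ldots,\xi_m\sim N(0,\sigma^2I)$ with average $\bar\xi$, and add $\xi_j-\bar\xi$ to the average of the draws. This produces $m$ independent samples from $N(\mu_i,\sigma^2I)$, which we store until they are requested.

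The composite algorithm reproduces the law $Q$ exactly on the noisier Gaussian arms. It uses at most $(n/m+K)(m+1)\le(1+2\eps/3)n$ draws when $C$ is large. Apply Theorem~\ref{thm:linear} to it, and add the cost and the failure probability of the pilot.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regression}]
Change coordinates so that $G=I$ and $\|x_i\|^2\le\ell$. For a set $W$ of rows, write $G_W=\sum_{i\in W}x_ix_i^\top$. Let $r=\lceil8L\rceil$.

We first set aside rows for a pilot. Given $W$, take a vertex of the nonempty polytope
\[
\Big\{u\in[0,1]^W:\ \sum_{i\in W}u_ix_ix_i^\top=\frac\eps rG_W\Big\}.
\]
It has at most $k^2$ fractional coordinates. So the block $W'=\{i:u_i=1\}$ satisfies $\frac\eps rG_W-k^2\ell I\preceq G_{W'}\preceq\frac\eps rG_W$. Starting from all rows, remove $r$ such blocks in succession. The remaining rows always have Gram matrix at least $(1-\eps)I\succeq\frac12I$. If $c$ is small enough, each block therefore has Gram matrix at least $\frac\eps{4r}I$.

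Let $\rho^2=16rk\sigma^2/\eps$. By Markov's inequality, least squares on a block is within $\rho$ of $\theta$ with probability at least $\frac34$. By Hoeffding's inequality, this holds for more than half of the blocks except with probability $e^{-r/8}\le\delta/2$. Let $\theta_0$ be a block estimate that is within $2\rho$ of more than half of the block estimates. On the event just described, such an estimate exists and satisfies $\|\theta_0-\theta\|\le3\rho$. Condition on a pilot with this property.

On the remaining rows, $Y_i-\ip{x_i}{\theta_0}$ has mean $\ip{x_i}{\theta-\theta_0}$. Its second moment is at most $\sigma^2+9\ell\rho^2\le(1+\eps)\sigma^2$, again for small $c$. Apply Simulator~\ref{alg:linear} with this bound and $\lambda=k/(9\rho^2)$. The simulated variance is $(1+\eps)^2\sigma^2$, and the factor in Theorem~\ref{thm:linear} is at most $e^H$, where
\[
H=\frac k2+\frac{25k}\eps\log\Big(1+\frac{144r}\eps\Big)=O\Big(\frac k\eps\log\frac L\eps\Big).
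\]

Output $\theta_0$ plus the least squares estimate from the synthetic responses. Under Gaussian noise, concentration of the Gaussian norm bounds its error by
\[
\frac{(1+\eps)\sigma}{\sqrt{1-\eps}}\Big(\sqrt k+\sqrt{2(L+H)}\Big),
\]
except with probability $e^{-L-H}$. Under the real noise, the same bound thus fails with probability at most $e^{-L}=\delta/2$. Finally, $(1+\eps)/\sqrt{1-\eps}\le1+3\eps$ for $\eps\le\frac12$.
\end{proof}

\section{Misspecified Models and Infinite Classes}
\label{app:infinite}

\begin{proposition}\label{prop:misspecified}
Keep the second moment bound in~\eqref{eq:model}. Suppose only that the conditional means $\mu_t$ satisfy $\sum_t\|\mu_t-f(x_t)\|^2\le\Gamma\sigma^2$, and that $\|f(x_t)\|\le\sigma$ for all $t$, almost surely. Then Theorems~\ref{thm:main} and~\ref{thm:linear} hold with an additional factor $e^{25\Gamma/\eps}$.
\end{proposition}

\begin{proof}
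In the rescaled units, Lemma~\ref{lem:fair} gives $\prod_tm_t\le e^{\Gamma\sigma^2/(2\gamma)}\le e^{25\Gamma/\eps}$. Use this value of $m$ in Proposition~\ref{prop:main}. The rest of both proofs is unchanged.
\end{proof}

\begin{corollary}
Let $\cF$ be any class of models bounded in norm by $\sigma$. Suppose it contains $N$ models such that every $f\in\cF$ is uniformly within $\alpha\sigma$ of one of them. Run Simulator~\ref{alg:main} with the uniform distribution on these $N$ models. Then for every algorithm, every $f\in\cF$, every environment satisfying~\eqref{eq:model} and every $n$-round event,
\[
P(E)\le\exp\Big(\frac{50\log N+26n\alpha^2}\eps\Big)\,Q_f(E)^{1-\eps}.
\]
\end{corollary}

\begin{proof}
Let $g$ be one of the $N$ models within $\alpha\sigma$ of $f$. Proposition~\ref{prop:misspecified} gives $P(E)\le N^{50/\eps}e^{25n\alpha^2/\eps}Q_g(E)$. For $r\ge1$, the Gaussian likelihood ratio of one round has conditional $r$-th moment at most $e^{r(r-1)\alpha^2/2}$ under $Q_f$. H\"older's inequality with $r=1/\eps$ then gives $Q_g(E)\le e^{n\alpha^2/(2\eps)}Q_f(E)^{1-\eps}$.
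\end{proof}

\end{document}
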